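\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem*{thmnoname}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{obs}{Observation}
\newtheorem{claim}[Theorem]{Claim}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\ }

\title{Coloring hereditary hypergraphs\\ with two and with many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that every set of vertices of a hypergraph has a $2$-coloring in which the edges with at least $m$ vertices in the set get both colors. We prove that then there is a $k$-coloring in which the edges with at least $k^{1+o(1)}$ vertices get all $k$ colors, where the $o(1)$ term depends only on $m$ and $k$. This settles the conjecture that {\em hereditary $2$-colorability} implies {\em polychromatic $k$-colorability}, and the exponent is best possible. In particular, whenever the finite $m$-fold coverings of point sets by a family of regions split into two coverings, the finite $k^{1+o(1)}$-fold coverings split into $k$.
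\end{abstract}

\section{Introduction}\label{intro}

Let $H=(V,E)$ be a finite hypergraph. Its {\em trace} on a set $X\subseteq V$ has vertex set $X$ and edges $e\cap X$, $e\in E$. A family of hypergraphs is {\em hereditary} if it is closed under taking traces and deleting edges. The hypergraphs defined by points and regions of a given type form such a family, in the primal and in the dual setting.

\begin{definition}
Let $m_{k,t}(H)$ be the smallest $s$ such that every $X\subseteq V$ has a $k$-coloring in which each edge with at least $s$ vertices in $X$ has at least $t$ vertices of each color. We write $m_k(H)=m_{k,1}(H)$. For a family of hypergraphs we take the supremum over its members.
\end{definition}

Clearly $m_k\ge k$, unless all edges are small. Berge \cite{berge} proved that $m_2=2$ implies $m_k\le k$. It was conjectured in \cite{ppt} that $m_2<\infty$ implies $m_k<\infty$ for every hereditary family. The recent survey \cite{survey} records that this is known only for $m_2=2$, and asks whether $m_k$ is even polynomial or linear in $k$. P\'alv\"olgyi \cite{pal2,pal3} constructed families in which $m_3$ is about $\frac83m_2$. He also proved that $m_2<\infty$ implies $\eps$-nets of size $O(1/\eps)$, as a linear bound on $m_k$ would.

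We prove the conjecture with an almost linear bound. Our two main theorems are as follows.

\begin{thmnoname}(Theorem \ref{main})
For every $m$ and $\eps>0$ there is a $C$ such that $m_2(H)\le m$ implies $m_k(H)\le Ck^{1+\eps}$ for all $k$.
\end{thmnoname}

\begin{thmnoname}(Theorem \ref{robust})
For every $m$ there are $C$ and $c$ such that $m_2(H)\le m$ implies $m_{q,t}(H)\le Cq(\log q)^c\,t$ for all $q\ge2$ and $t\ge t_0(m,q)$.
\end{thmnoname}

Nothing else is assumed about $H$. In particular its edges may have arbitrarily different sizes, and a large edge need not contain a smaller one. Table \ref{results} compares the bounds with earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
hypergraphs & earlier bound on $m_k$ & Theorem \ref{main}\\
\hline\hline
$m_2=2$ & $k$ \cite{berge} & \\
\hline
$m_2=m$, for any fixed $m\ge3$ & not known to be finite & $k^{1+o(1)}$\\
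\hline
octants; dual of bottomless rectangles & $O(k^{5.09})$ \cite{ckmu,kp} & $k^{1+o(1)}$\\
\hline
\end{tabular}
\caption{bounds on $m_k$}\label{results}
\end{table}

\subsection{Relation to geometric colorings and cover decomposition}

Keszegh \cite{keszegh} showed that $m_2\le4$ for half-planes and for bottomless rectangles, both when points are colored and when regions are colored. Linear bounds on $m_k$ were later found for half-planes \cite{sy}, for points with respect to bottomless rectangles \cite{asinowski} and for translates of a convex polygon \cite{gv}. Each of these proofs uses the geometry of the regions. Theorem \ref{main} says that, up to a factor $k^{o(1)}$, such a bound follows from the case of two colors alone.

When regions are colored, the color classes are coverings. So let $\mathcal R$ be a family of regions such that every finite $m$-fold covering of any point set by members of $\mathcal R$ splits into two coverings. Then every finite $k^{1+o(1)}$-fold covering by members of $\mathcal R$ splits into $k$ coverings.

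\subsection{Outline and tools}

In Section \ref{secgraph} we find a sparse graph on $V$ which is dense inside every edge of $H$. It provides the order in which the vertices will be colored. In Section \ref{sectwo} we prove $m_{2,t}=O(t)$. Iterating this gives a polynomial bound on $m_k$, but a constant factor is lost at every halving. In Section \ref{secmany} we split into $q$ colors at once and lose only a power of $\log q$. The coloring is greedy: a vertex gets a color that some edge through it still lacks. The main task is to show that the other edges through the vertex can afford this.

Throughout the paper $m\ge2$ is fixed and $m_2(H)\le m$. The letter $C$ and the $O$-notation stand for constants depending only on $m$, unless stated otherwise. Logarithms are binary. A red-blue coloring of $X\subseteq V$ is {\bf good} if every edge with at least $m$ vertices in $X$ gets both colors. All statements about $H$ apply to its traces too. A shattered set of size $2m-1$ has no good coloring, so $H$ has VC-dimension less than $2m$.

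We use the minimax theorem, the Sauer--Shelah lemma, the Local Lemma, and the inequalities of Hoeffding, Shearer and Pinsker. One proof uses ultraproducts and their Loeb measures, for which see \cite{es}. We also need the theorem of Chv\'atal and Szemer\'edi \cite{cs}: a digraph on $n$ vertices with all in-degrees at least $d\ge1$ has a directed cycle of length at most $2n/(d+1)$.

\begin{obs}\label{girth}
Let the vertices of a nonempty digraph have nonnegative weights. If there is no directed cycle of length at most $g$ (loops included), then the in-neighbors of some vertex carry at most a $2/g$ fraction of the total weight.
\end{obs}
\begin{proof}
Otherwise perturb the weights to positive rationals, replace every vertex by a proportional number of copies, and apply the theorem.
\end{proof}

\section{Sparse graphs}\label{secgraph}

In a hypergraph with weighted edges, $d(u)$ and $d(u,v)$ denote the total weight of the edges containing $u$, and containing both $u$ and $v$. The next lemma is proved by the sampling and telescoping argument of \cite[Theorem 2]{pal3}. Only the source of the almost perfect packing is different.

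\begin{lemma}\label{spread}
There are $r\ge m$ and $\eta>0$, depending only on $m$, with the following property. If a nonempty $r$-uniform hypergraph has positive edge weights with $d(u,v)\le\eta d(u)$ for all $u\ne v$, then it has $m_2>m$.
\end{lemma}

\begin{proof}
Put $L=16m$ and $A=e^{256}$, take $r>128AL$, and let $p=L/r$. Suppose that $m_2\le m$. Delete isolated vertices and take very many disjoint copies of the hypergraph. Let $y(e)$ be the weights and $W$ their sum, so $\sum d(v)=rW$. Let $V_i$ be the class of vertices with $2^{i-1}<d(v)\le2^i$.

A {\em packing} is a nonnegative weighting $z$ of the edges in which the weight through every $v$ is at most $d(v)$. We write $\sigma_z(v)$ for the slack at $v$ and $|z|\le W$ for the total weight. Put a Poisson number of {\em marks}, with mean $p$, on every vertex independently.

\step{A packing that avoids the marks.}
Give every edge $e$ without marks the weight $y(e)\exp(p(r-1))$. The expected total is at least $(1-p)W$. The weight through $v$ is at most the sum $Z_v$ of $y(e)\exp(p(r-1))$ over the edges $e\ni v$ with no mark on $e\setminus\{v\}$. We have $\Ex Z_v=d(v)$ and
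\[
\operatorname{Var}Z_v\le e^{2L}\sum_{u\ne v}d(u,v)^2\le e^{2L}r\eta\,d(v)^2 .
\]
For small $\eta$, removing all overloads therefore costs at most $pW$ in expectation. By Markov's inequality, with probability at least $1/2$ there is a packing $z^*$ on the edges without marks with $W-|z^*|\le4pW$.

\step{Telescoping.}
Let $V_i$ have $n_i$ marks and let $N_i=\sum_{j\ge i}n_j$. With probability close to $1$, all $n_i$ lie between $p|V_i|/2$ and $2p|V_i|$. We condition on such values. Then the marks of $V_i$, numbered from $1$ to $n_i$, are placed independently and uniformly.

Given a red-blue coloring of the marks, put $D_j(z)=p\sum_{v\in V_j}\sigma_z(v)$, and let $B_j(z)$ be the sum of $\sigma_z$ over the blue marks of $V_j$. Let $Y_i$ consist of the packings that vanish on every edge with a red mark or with a mark in some $V_j$, $j<i$. Define
\[
F_i=\min_{z\in Y_i}\Big(A\sum_{j<i}D_j(z)+\sum_{j\ge i}B_j(z)\Big).
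\]
We claim that with probability close to $1$,
\begin{equation}\label{tele}
F_i\le F_{i+1}+2^iN_i/256\qquad\text{for all $i$ and all colorings.}
\end{equation}
If $V_i$ is empty then $F_i=F_{i+1}$. Otherwise fix the colors of the $N_i$ marks in the classes $j\ge i$; the other colors play no role. Expose the places of all marks except the blue marks of $V_i$. This determines a $z\in Y_i$ minimizing $A\sum_{j\le i}D_j+\sum_{j>i}B_j$. The minimum is at most $F_{i+1}$, since $Y_{i+1}\subseteq Y_i$. Now $B_i(z)/2^i$ is a sum of independent variables in $[0,1]$ with mean at most $2D_i(z)/2^i$. Hence
\[
\Ex\exp\big(256B_i(z)/2^i\big)\le\exp\big(2AD_i(z)/2^i\big),
\]
and $B_i(z)>AD_i(z)+2^iN_i/256$ has probability at most $e^{-N_i}$. There are $2^{N_i}$ colorings, and the number of nonempty classes does not grow with the number of copies. The claim follows.

Fix an outcome in which $z^*$ exists, the $n_i$ are as above and \eqref{tele} holds. On each vertex with several marks use both colors, and on the vertices with one mark use a good coloring. Then every edge with at least $m$ marks has both colors. The sum of $d$ over all marks is at least $LW/4$, so we may assume that its sum over the blue marks is at least $LW/8$. An edge without red marks has fewer than $m$ marks. So the first $F_i$ is at least $LW/8-mW=LW/16$. The one after the last class is at most $Apr(W-|z^*|)\le4ApLW<LW/32$. As $\sum_i2^iN_i\le2\sum_j2^jn_j\le8LW$, this contradicts \eqref{tele}.
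\end{proof}

From now on $r$ is the constant of Lemma \ref{spread}. Suppose that $V$ is partitioned into {\em cells}. A {\bf $z$-piece} is obtained from an edge by deleting all of its vertices in at most $z$ cells. The $0$-pieces are the edges.

\begin{lemma}\label{sparse}
Let $S\ge x\ge r$ and $z\ge0$. There is a graph on $V$, having an orientation with out-degrees at most $C(z+1)^r(S/x)^rS$, with the following property. If $A$ is a subset of a $z$-piece of size at most $S$ and $|A|\ge x$, then $A$ spans at least $|A|^2/(2r^2)$ edges of the graph.
\end{lemma}

\begin{proof}
We consider only pieces of size at most $S$, and for each we fix an edge it comes from. Let $\delta=\frac12(x/rS)^r$. It suffices that every piece contains at most $\delta S^r$ independent $r$-sets. Indeed, then at least half of the $r$-subsets of $A$ contain an edge of the graph, and double counting gives the bound.

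Put $\delta'=\delta(z+1)^{-r}/24$ and $K=1/(\eta\delta')$. Take any probability distribution on the pieces, regarded as a weighting. Draw an arc from $u$ to $v$ if $d(u,v)\ge d(u)/K>0$. The out-degrees are at most $KS$. We show that a random piece has on average at most $\delta S^r/2$ independent $r$-sets.

Suppose not. Select each cell with probability $1/(z+1)$, and put each vertex of a selected cell into $X$ with probability $1/S$. A given $r$-subset of a piece is the trace on $X$ of the corresponding edge with probability at least $(z+1)^{-r}S^{-r}/12$. Keep the pieces for which this trace is an independent $r$-subset of the piece. Their expected weight exceeds $\delta'$, while $\Ex\sum_{v\in X}d(v)\le1$. So for some $X$ their weight exceeds $\delta'\sum_{v\in X}d(v)$.

Regard the kept traces as a weighted $r$-uniform hypergraph. As long as some $v$ has positive degree less than $\delta'd(v)$ in it, delete the traces through $v$. Something remains. In the remainder, a pair $u,v$ of positive codegree is joined by no arc, so its codegree is less than $d(u)/K=\eta\delta'd(u)$. This contradicts Lemma \ref{spread}.

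By the minimax theorem there is a random digraph with out-degrees at most $KS$ in which every piece has at most $\delta S^r/2$ independent $r$-sets in expectation. Keep the arcs that have probability at least $1/(2r^2)$. The out-degrees are now at most $2r^2KS$. An $r$-set containing no kept arc is independent in the random digraph with probability at least $1/2$, so every piece has at most $\delta S^r$ such sets.
\end{proof}

We use these graphs through the usual degeneracy order, as is done for Delaunay graphs in \cite{aloupis}.

\begin{obs}\label{order}
Let $G_1,\dots,G_n$ be graphs on $V$, where $G_j$ has an orientation with out-degrees at most $D_j$. Give the edges of $G_j$ weight $1/D_j$. Then $V$ has an order in which the edges from any vertex to earlier vertices have total weight at most $2n$.
\end{obs}
\begin{proof}
Every set $U$ spans weight at most $n|U|$. Put a vertex of smallest weighted degree last, and repeat.
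\end{proof}

\begin{lemma}\label{shallow}
For $\Gamma,F\ge2$ and $z\ge0$, $V$ can be partitioned into $C(z+1)^r\Gamma^{r+1}\log F$ classes so that every $z$-piece $P$ with $|P|\le F$ has at most $\max(r,|P|/\Gamma)$ vertices in each class.
\end{lemma}
\begin{proof}
For every power of two $S$ between $r$ and $2F$, take the graph $G_S$ of Lemma \ref{sparse} with $x=\max(r,S/2\Gamma)$. Color greedily with $D$ colors in the order of Observation \ref{order}, always choosing a color of least weight among the earlier neighbors. Then a vertex has $O((z+1)^r\Gamma^rS\log F/D)$ earlier $G_S$-neighbors of its own color. For $D$ as in the statement this is less than $S/(4r^2\Gamma)$. If $S/2<|P|\le S$ and $P$ had $x$ vertices of one color, one of them would have at least $x/(2r^2)$ such neighbors.
\end{proof}

\section{Coloring with two colors}\label{sectwo}

Lemma \ref{shallow} says nothing about very large edges. We first deal with these.

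\begin{claim}\label{eight}
There is a $c=c(m)$ such that for every $t\ge2$, $V$ can be partitioned into $8$ parts so that every edge of size at least $t^c$ has at least $t$ vertices in each of two parts.
\end{claim}

\begin{proof}
Let $T=4t$ and let $R$ be a large constant power of $T$. We find three red-blue colorings such that every edge $e$ with $|e|\ge R$ has $T$ vertices of each color in one of them. Their common refinement is the required partition.

Split $V$ by a good coloring, split both parts in the same way, and continue for $R$ rounds. The resulting sets are the cells. Call a set {\em heavy} if it contains at least $m$ vertices of $e$. The first coloring consists of a good coloring of each cell. It serves $e$ if there are at least $T$ heavy cells.

Otherwise delete the heavy cells from $e$ to get a $T$-piece $P$ with $|P|\le m2^R$. If there is a heavy cell, then every round split off a vertex of $e$ from it, and $e$ meets more than $R$ cells. So in any case $|P|\ge R-T$.

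Lemma \ref{shallow} with $z=T$ and $\Gamma=2T$ gives a partition into $D(F)=CT^{2r+1}\log F$ classes. If $2mD(F)\le|P|\le F$, then half of $P$ lies in heavy classes, so there are at least $T$ of these. A good coloring of each class then serves $e$. We use this for $F_1=m2^R$ and for $F_2=2mD(F_1)$. These two colorings cover all cases, since $2mD(F_2)=O(T^{2r+1}\log(TR))\le R-T$.
\end{proof}

\begin{claim}\label{disperse}
Let $M$ be large and $\Gamma=\lceil\log^2M\rceil$. Then $V$ can be partitioned into at most $\sqrt M$ parts so that, for every edge $e$ and integer $x\le\min(M,|e|)$, some $x$-subset of $e$ has at most $x/\Gamma+r+1$ vertices in each part.
\end{claim}

\begin{proof}
Let $j=\lceil\log\Gamma\rceil$ and $F=M^{2c^j}$. Applying Claim \ref{eight} recursively $j$ times gives $8^j$ parts such that every edge of size at least $F$ has $M^2$ vertices in each of $\Gamma$ parts. Refine this partition by that of Lemma \ref{shallow} with $z=0$. The number of parts is polynomial in $\log M$. An edge of size at least $F$ still has $M$ vertices in each of $\Gamma$ parts, which suffices. From a smaller edge we take vertices in proportion to its intersections with the parts.
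\end{proof}

In the next proof parts are merged along a random bipartite graph. The idea is related to condensing weak random sources by walks on lossless expanders \cite{dmoz}.

\begin{Theorem}\label{two}
There is an integer $B=B(m)\ge2$ with $m_{2,t}(H)\le Bt$ for every $t\ge1$.
\end{Theorem}

\begin{proof}
Let $M_0$ be a large constant power of two, $B=32mM_0^2$ and $s=Bt$. We maintain a partition of $V$ into $s$ possibly empty classes. For every edge $e$ with $|e|\ge s$ we also maintain a set $Q_e\subseteq e$ with at most $M$ vertices in each class. At the start all vertices are in one class, $|Q_e|=s$, and $M$ is the power of two with $s\le M<2s$. We halve $M$ until it equals $M_0$, as follows.

Split each class into $D\le\sqrt M$ numbered parts by Claim \ref{disperse}. Choose $Q_e$ anew as in that claim, keeping its size in each class. Take random permutations $\pi_1,\dots,\pi_D$ of $\{1,\dots,s\}$, and move part $i$ of class $a$ to the new class $\pi_i(a)$. Let $n=\lceil2s/M\rceil\le4s/M$. The probability that some $n$ old classes send $10n$ parts to some $n$ new classes is at most
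\[
\binom sn^2\binom{nD}{10n}\Big(\frac ns\Big)^{10n}\le\big(e^2M^5(4/M)^8\big)^n<1 .
\]
Fix permutations for which this does not happen.

At most $n$ new classes contain more than $M/2$ vertices of $Q_e$. We delete their vertices from $Q_e$. These classes receive at most $Dn$ parts. The $n$ old classes that send them the most parts send fewer than $10n$ together, so every other old class sends fewer than $10$. The number of deleted vertices is thus at most
\[
10nM/\Gamma+10s/\Gamma+(r+1)Dn=O(s/\log^2M).
\]
The sum over all powers of two $M>M_0$ is at most $s/2$. So in the end $e$ meets at least $s/(2M_0)$ classes.

Unite the classes in groups of $8mM_0$. The groups with fewer than $m$ vertices of $e$ account for at most $s/(8M_0)$ of the classes it meets. Hence at least $s/(32mM_0^2)=t$ groups have $m$ vertices of $e$. Take a good coloring of each group.
\end{proof}

\section{Coloring with many colors}\label{secmany}

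\subsection{When an edge can yield to another}\label{secyield}

In this subsection all edges have at most $S$ vertices. We are given a graph $G_0$ and an order $<$ on $V$ such that
\begin{itemize}
\item every subset $A$ of an edge with $|A|\ge r$ spans at least $|A|^2/(2r^2)$ edges of $G_0$;
\item every vertex has at most $S^{r+2}$ earlier neighbors in $G_0$.
\end{itemize}
By Ramsey's theorem there is an $h=h(m)$ such that any $h$ vertices of an edge contain an $m$-clique of $G_0$. We also fix $0<\delta<1/2$.

\begin{definition}
A {\bf scheme} $\omega$ consists of a partition of $V$ into {\em types}, an order $\prec$ on $V$, an integer $w$ with $S^{0.9}\le w\le S$, a graph $G_\omega$ on $V$ of maximum degree at most $\exp(\log^3S)$, and, for each edge $e$, a set of vertices called {\bf thin} in $e$. We require:
\begin{itemize}
\item[(a)] If $v$ is thin in $e$, then $v\in e$, and at least $w$ vertices $u\prec v$ of $e$ have the type of $v$. The $\prec$-last $w$ of them form the {\bf window} $W(e,v)$.
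\item[(b)] The orders $<$ and $\prec$ agree on any two $G_0$-adjacent vertices that are thin in $e$.
\end{itemize}
A vertex $v\in e$ is {\bf flat} in $e$ if $e$ contains at least $w$ of its $G_\omega$-neighbors of the same type. An edge $e$ {\bf yields} to an edge $f$ at $v\in e\cap f$ if $v$ is thin in $e$ and one of the following holds:
\begin{itemize}
\item $v$ is flat in $f$;
\item $v$ is thin in $f$, and more than $\delta w$ vertices $u\in W(f,v)\setminus e$ satisfy $u\succeq\min_\prec W(e,v)$.
\end{itemize}
\end{definition}

A {\bf star} is an edge $e$ together with an edge $f_v\ni v$ for every $v\in e$. A {\bf staircase} of the star is a sequence $v_1<\dots<v_n$ in $e$ with $v_a\notin f_{v_b}$ whenever $a<b$. It is {\em yielding} if $e$ yields to $f_v$ at each of its vertices $v$.

The model for the next lemma is the tree hypergraph of \cite{ptt}, whose edges are the root-to-leaf paths and the sets of siblings. A path that meets one set of siblings after another forms a staircase, and this is why that hypergraph is not $2$-colorable.

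\begin{lemma}\label{scheme}
If $S$ is large in terms of $m$ and $\delta$, there is a random scheme with the following properties for every star. The expected number of vertices of $e$ that are neither thin nor flat in $e$ is at most $\delta S$. The expected number of yielding staircases of length $h$ is at most $\delta S^h$.
\end{lemma}

\begin{proof}
The {\em loss} of a scheme on a star is the first of these two counts divided by $S$, plus the second divided by $S^h$. It is at most $2$. By the minimax theorem it suffices to find, for every probability distribution on the stars, one scheme with expected loss at most $\delta$.

\step{Step 1. Levels.}
Let $A=\bigcup_vf_v$ be the union of the random star, so $e\subseteq A$ and $|A|\le S^2$. Let $d(u)=\Pr[u\in A]$, $\Lambda=S^{r+7}$ and $n=\lceil\log S\rceil$. Sort the vertices into bands $\Lambda^{-i-1}<d(u)\le\Lambda^{-i}$. Discard the vertices with $d(u)=0$ and the bands in one residue class modulo $n$, chosen so that $e$ loses at most $S/n$ vertices on average. The maximal runs of remaining bands are the {\em levels} $1,2,\dots$, in decreasing order of $d$. We write $\ell(u)$ for the level of $u$. Within a level $d$ varies by a factor at most $\Lambda^n$, and from one level to the next it drops by a factor at least $\Lambda$.

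Let $\prec$ order the vertices by level and then by $<$, with the discarded vertices last. Let $G_\omega$ consist of the $G_0$-adjacent pairs $u<v$ in a common level with $\Pr[u,v\in A]\ge d(u)/\Lambda^{n+1}$. Its degrees are at most $S^{r+2}+S^2\Lambda^{n+1}\le\exp(\log^3S)$.

Let $X$ contain each undiscarded vertex independently with probability $p=1/S$, and color $X$ by a good coloring, fixed for each possible $X$. Let $\cF_\lambda$ record $X$ and its colors on the levels up to $\lambda$. We claim that with probability $1-o(1)$ the star is {\em typical}, meaning that $e$ has $o(S)$ discarded vertices and
\begin{itemize}
\item[(T1)] for every $\lambda$, the joint distribution of $\cF_\lambda$ and of $X\cap A$ on the levels after $\lambda$ is within total variation distance $S^{-2}$ of the product of the two distributions;
\item[(T2)] if $u<v$ are undiscarded $G_0$-adjacent vertices of $A$, then $\ell(u)\le\ell(v)$;
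\item[(T3)] if equality holds in (T2), then $uv$ is an edge of $G_\omega$.
\end{itemize}
For (T2), and also for (T3), the expected number of violating pairs is at most $\sum_vS^{r+2}d(v)/\Lambda\le S^{-3}$. For (T1), let $N_\lambda$ be the number of vertices on the levels up to $\lambda$, and let $D_\lambda$ be the largest value of $d$ on the later levels. The mutual information of $\cF_\lambda$ and the whole later part of $X$ is at most $N_\lambda$ bits, since only the colors carry such information. The vertices enter $X$ independently, and each later one lies in $A$ with probability at most $D_\lambda$. By Shearer's inequality, the mutual information of the two objects in (T1) is therefore at most $D_\lambda N_\lambda$ on average over the stars. Now $\sum_\lambda D_\lambda N_\lambda\le2\sum_ud(u)/\Lambda\le2S^2/\Lambda$, and the inequalities of Markov and Pinsker give (T1).

\step{Step 2. Passing to the limit.}
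Suppose that no suitable scheme exists for a sequence of instances with $S\to\infty$, and take their ultraproduct. A probability is {\em appreciable} if it is not infinitesimal. A set of vertices is {\em large} if its size divided by $S$ is appreciable. We measure $j$-tuples of vertices of $e$ by the Loeb measure that comes from giving each tuple the weight $S^{-j}$. Almost every star is typical.

For an undiscarded vertex $u$ define the random variable
\[
\beta(u)=\Pr[\,u\text{ is red}\mid u\in X,\ \cF_{\ell(u)-1}\,],
\]
with value $1$ if the condition has probability $0$. For a star and an undiscarded $v\in e$, let $U_\gamma(v)$ consist of the undiscarded $u\in f_v\setminus e$ such that $\ell(u)\le\ell(v)$ and $e\cup f_v$ has at most $\gamma S$ vertices on the levels in $(\ell(u),\ell(v)]$. Call $v$ {\em $(\gamma,\theta,\eps,\xi)$-shielded} if there is an event $\mathcal E$ of probability at least $\theta$ on which $\beta(v)\ge1-\xi$ and for which
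\[
\sum_{u\in U_\gamma(v)}\Pr[\,\mathcal E,\ \beta(u)\ge1-\xi\,]\le\eps S .
\]
Call it {\em $(\gamma,\theta)$-shielded} if for every standard $\eps>0$ this holds for all sufficiently small standard $\xi>0$. Call it {\em shielded} if it is $(\gamma,\theta)$-shielded for some standard $\gamma,\theta>0$. Finally, $v$ is {\em light} if the part of $e$ on the level of $v$ is not large. All these properties are measurable.

\step{Step 3. In a typical star, the staircases $v_1,\dots,v_m$ of light unshielded vertices with strictly increasing levels have measure zero.}

Call $\lambda\ge0$ {\em early} for $v$ if the part of $e\cup f_v$ on the levels in $(\lambda,\ell(v)]$ is large. For a sequence $(v_{b+1},\dots,v_m)$ let $Z=\bigcup_{i>b}f_{v_i}$, and let $L(\lambda)$ be the following event:
\begin{quote}
on the levels up to $\lambda$, the set $X\cap e$ has at least $b$ vertices and is entirely blue, and the set $X\cap Z$ is entirely red.
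\end{quote}
The sequence is {\em loaded} if $L(\lambda)$ has appreciable probability for some $\lambda$ that is early for $v_{b+1}$. For $b=m$ any $\lambda$ is allowed. The empty sequence is not loaded. Otherwise, by (T1), it could happen that $L(\lambda)$ holds and $X$ avoids $e$ on all later levels, and the coloring would not be good.

We first prove the following.
\begin{itemize}
\item[$(*)$] If $(v_{b+1},\dots,v_m)$ is loaded and $v=v_{b+1}$ is unshielded, then for some standard $\theta>0$ we have $\Pr[\,L(\ell(v)-1),\ \beta(v)\le1-\theta\,]\ge\theta$.
\end{itemize}
Suppose not, and write $f=f_v$. Let $L^a(\lambda)$ be the event that $L(\lambda)$ holds and $X\cap f$ has at least $a$ vertices on the levels up to $\lambda$. These vertices are red. As above, (T1) shows that $L^m(\lambda)$ never has appreciable probability. Take the largest $a$ for which $L^a(\lambda)$ has appreciable probability for some early $\lambda$, and fix this $\lambda$. For $j>\lambda$, let $\mathcal E_j$ be the event that $L^a(\lambda)$ holds and $X$ avoids $e\cup Z$ on the levels strictly between $\lambda$ and $j$.

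The event $\mathcal E_{\ell(v)}$ has appreciable probability by (T1), and it implies $L(\ell(v)-1)$. As $(*)$ fails, for each standard $\xi>0$ we have $\beta(v)\ge1-\xi$ on all but an infinitesimal part of it. Since $\lambda$ is early, there is a standard $\gamma>0$ such that $U_\gamma(v)$ lies on levels after $\lambda$. The events $\mathcal E_j$ decrease with $j$, and $v$ is unshielded. So for some standard $\eps>0$,
\begin{equation}\label{safe}
\sum_{u\in U_\gamma(v)}\Pr[\,\mathcal E_{\ell(u)},\ \beta(u)\ge1-\xi\,]>\eps S
\end{equation}
holds for arbitrarily small standard $\xi$, and hence for some infinitesimal $\xi$. Call $u$ {\em safe} if $\beta(u)\ge1-\xi$ for this $\xi$. This is decided by $\cF_{\ell(u)-1}$. The probability that $u$ is safe, in $X$ and blue is at most $\xi p$.

\step{Case 1. One level $j$ contributes an appreciable multiple of $S$ to \eqref{safe}.}
Then with appreciable probability $\mathcal E_j$ holds and $f$ has a large set of safe vertices on level $j$. By (T1), with appreciable probability, $X\cap f$ on the levels from $j$ on consists moreover of exactly $m$ of them. Except with infinitesimal probability, $X\cap f$ is then entirely red. This is impossible.

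\step{Case 2. No level does.}
Then there is a $\lambda'$ such that the levels up to $\lambda'$, and also those after it, contribute at least $\eps S/3$. In particular $\lambda'$ is early for $v$. For $u\in U_\gamma(v)$ with $\ell(u)\le\lambda'$, consider the event that $\mathcal E_{\ell(u)}$ holds, that $u$ is the only vertex of $X\cap(e\cup Z)$ on the levels in $[\ell(u),\lambda']$, and that $u$ is red. By (T1) its probability is at least
\[
4^{-m-1}p\,\Pr[\,\mathcal E_{\ell(u)},\ u\text{ is safe}\,]-S^{-2}-\xi p .
\]
These events are disjoint, and each implies $L^{a+1}(\lambda')$ because $u\in f\setminus e$. So $L^{a+1}(\lambda')$ has appreciable probability, against the choice of $a$. This proves $(*)$.

\medskip
Now suppose that the staircases in question have positive measure. For almost all of them $0$ is early for $v_1$. Also, for almost all of them no $f_{v_b}$ has a large part on the level of any $v_a$ with $a<b$. Indeed, $f_{v_b}$ has large parts on only countably many levels, and the light vertices on one level have measure zero. Take an internal set $\cT_0$ of staircases with these further properties, such that $\tau=|\cT_0|/(2mS^m)$ is appreciable. Let $\cT_{b+1}$ consist of the sequences $(v_{b+2},\dots,v_m)$ that extend to a member of $\cT_b$ by at least $\tau S$ choices of $v_{b+1}$. Then $\cT_m$ contains the empty sequence. We get a contradiction by showing that all members of every $\cT_b$ are loaded. For $b=0$ take $\lambda=0$.

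Fix a member of $\cT_{b+1}$, let $Z'=\bigcup_{i>b+1}f_{v_i}$, and let $Q$ be its large set of choices for $v_{b+1}$. For $v\in Q$ write $L_v$ for the event $L(\ell(v)-1)$ of the extended sequence. By induction $(*)$ applies to every $v\in Q$. As $Q$ is internal, one standard $\theta$ serves for all of them. By (T1),
\[
\Pr[\,L_v,\ v\in X,\ v\text{ is blue}\,]\ge\theta^2p/2 .
\]
No level that meets $Q$ carries a large part of $e\cup Z'$. Hence there is an interval $I$ of levels that carries at most $\theta^2S/4$ vertices of $e\cup Z'$, such that $Q$ has a large part on $I$ and a large part after $I$. For $v\in Q$ on $I$, add to the displayed event the condition that $v$ is the only vertex of $X\cap(e\cup Z')$ on $I$. The probability remains at least $\theta^2p/4$, and the events become disjoint. Since $v\notin Z'$, each of them implies the event $L(\max I)$ of our member of $\cT_{b+1}$. If $b+1<m$, then $\max I$ is early for $v_{b+2}$, thanks to the part of $Q$ after $I$. So the member is loaded, and Step 3 is complete.

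Among the staircases of length $h$ that consist of light vertices, almost all use $h$ different levels. Such a staircase contains an $m$-clique of $G_0$, whose levels increase by (T2). By Step 3 and Fubini's theorem, {\em the staircases of length $h$ that consist of light unshielded vertices have measure zero}.

\step{Step 4. The scheme.}
Measures now include the random choice of the star. Let $\delta'$ be standard and much smaller than $\delta/h$. Using continuity of the measure, we choose positive standard parameters in this order:
\begin{itemize}
\item $\gamma,\theta$, so that the shielded vertices that are not $(\gamma,\theta)$-shielded have measure at most $\delta'$;
\item an integer $R$ with $(1-\theta)^R\le\delta'$;
\item $\kappa$, so that the vertices that are not light, but whose level has fewer than $\kappa S$ vertices of $e$, have measure at most $\delta'$;
\item $\sigma=\delta'\gamma\kappa2^{-R}$ and $\eps=\theta\delta\delta'\sigma$, where we may assume $\gamma,\kappa<1$;
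\item $\xi$, so that the $(\gamma,\theta)$-shielded vertices that are not $(\gamma,\theta,\eps,\xi)$-shielded have measure at most $\delta'$.
\end{itemize}
Take $R$ independent samples of $X$. The type of an undiscarded vertex $u$ is the set of samples in which $\beta(u)\ge1-\xi$. The discarded vertices form one more type. Put $w=\lceil\sigma S\rceil$. An undiscarded vertex $v$ of an edge $e$ is thin in $e$ if $e$ contains no pair violating (T2), at most $w/2$ vertices of $e$ lie on the level of $v$, and at least $w$ of the last $\lfloor\gamma S/4\rfloor$ $\prec$-predecessors of $v$ in $e$ have its type. This is a scheme.

Consider a typical star and cut $e$ into $\prec$-intervals of $\lfloor\gamma S/4\rfloor$ vertices. In each interval at most $w$ light vertices of each type fail to be thin. At most $1/\kappa$ levels have $\kappa S$ or more vertices of $e$. On such a level, the vertices of one type that are not flat span a subgraph of $G_0$ with degrees less than $w$, by (T3). So there are at most $r^2w$ of them. Altogether, the vertices that are neither thin nor flat have measure $O(\delta')$.

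If $e$ yields to $f_v$ at $v$, then more than $\delta w$ vertices of $U_\gamma(v)$ have the type of $v$. Indeed, if $v$ is flat in $f_v$, then at least $w/2$ such vertices lie on the level of $v$. In the other case, for each $u$ counted in the definition of yielding, $e$ and $f_v$ each have at most $\gamma S/4+w/2$ vertices on the levels in $(\ell(u),\ell(v)]$, so $u\in U_\gamma(v)$.

Let $v$ be $(\gamma,\theta,\eps,\xi)$-shielded, with event $\mathcal E$. With probability at least $1-\delta'$ one of the $R$ samples lies in $\mathcal E$. The first such sample is distributed as $X$ conditioned on $\mathcal E$. So, given that it exists, the expected number of vertices in $U_\gamma(v)$ with the type of $v$ is at most $\eps S/\theta\le\delta'\delta w$. Hence $e$ yields to $f_v$ at $v$ with probability at most $2\delta'$.

On average over the samples, the vertices at which $e$ yields and which are shielded or not light thus have measure at most $5\delta'$. Almost every yielding staircase of length $h$ contains such a vertex. So for some samples the expected loss is $O(h\delta')<\delta$. This contradicts the choice of the sequence of instances.
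\end{proof}

\subsection{Coloring edges of comparable size}

\begin{Theorem}\label{bounded}
Let $q,K\ge2$ be integers and let $t$ be large in terms of $m,q,K$. If all edges have at most $Kt$ vertices, then there is a $q$-coloring in which every edge of size at least $Cq\log^{r+4}(qK)\,t$ has at least $t$ vertices of each color.
\end{Theorem}

\begin{proof}
Put $S=Kt$ and $\nu=\lceil\log(qK)\rceil+1$. With a large integer constant $C_1=C_1(m)$ let
\[
g=C_1\nu^{r+4},\qquad\alpha=\frac1{24g},\qquad\rho=\frac1{400r^2q},\qquad
\delta=\min\Big(\frac\rho{2g},\ \frac\alpha{2K},\ K^{-h-1}\Big).
\]
Let $G_0$ be the graph of Lemma \ref{sparse} for $S$, $x=r$ and $z=0$. For $1\le j\le\lceil\log K\rceil$ let $G_j$ be the graph for $S_j=2^jt$, $x_j=S_j/(40\nu)$ and $z=0$. Let $<$ be the order of Observation \ref{order} for all these graphs. From now on ``earlier'' refers to $<$. A vertex has at most $S^{r+2}$ earlier neighbors in $G_0$, and $O(\nu^{r+1}S_j)$ in $G_j$. All probabilities below, except in the choice of the seeds, refer to the random scheme of Lemma \ref{scheme}. The coloring will depend on its distribution, but not on its outcome.

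\step{Seeds.}
Let $G$ consist of the pairs that lie in $G_\omega$ with probability at least $S^{-2}$. Its degrees are at most $\Delta=S^2\exp(\log^3S)$. For $v\in e$ let $\varphi(e,v)$ be the probability that $v$ is flat in $e$ even when $G_\omega$ is replaced by $G_\omega\cap G$. It is smaller than $\Pr[v\text{ is flat in }e]$ by at most $1/S$, and it depends only on $v$ and $e\cap N_G(v)$. Put
\[
F(e)=\{v\in e:\varphi(e,v)\ge4\alpha\},\qquad I(e)=\{v\in e:\alpha\le\varphi(e,v)<4\alpha\}.
\]
Give every vertex independently a {\em seed}, equal to $0$ with probability $1/2$ and to each of $1,\dots,q$ with probability $1/(2q)$. We claim that for some choice of the seeds, in every set $F(e)$ and $I(e)$, each value occurs the expected number of times up to $o(t)$.

Each vertex of $F(e)$ has at least $S^{0.9}$ $G$-neighbors in $e$. A random choice shows that $F(e)$ is covered by $n_0=O(S^{0.1}\log S)$ neighborhoods in $G$. So it is the disjoint union of at most $n_0$ sets
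\[
(F(e)\cap N_G(u))\setminus(N_G(u_1)\cup\dots\cup N_G(u_i)),\qquad i<n_0 ,
\]
and likewise for $I(e)$. Such a set is determined by $u$, by the trace of $e$ on the ball of radius $2$ around $u$, and by those $u_1,\dots,u_i$ that lie in this ball. By the Sauer--Shelah lemma there are at most $\exp(S^{0.2})$ such sets for each $u$. Each of them meets at most $(\Delta^2+1)\exp(S^{0.2})$ others. In each, a deviation larger than $S^{0.7}$ has probability at most $2(q+1)\exp(-2S^{0.4})$. The Local Lemma gives seeds with no such deviation, and $n_0S^{0.7}=o(t)$. Fix these seeds.

\step{Requests.}
We color the vertices in the order $<$. Let $v$ be the next vertex and let $e,f\ni v$. The edge $e$ {\em lacks} the color $c$ if fewer than $t$ earlier vertices of $e$ have color $c$. In a given scheme, $c$ is {\em rare} for $e$ if $v$ is thin in $e$ and at most $\rho w$ earlier vertices in $W(e,v)$ have color $c$. The edge $e$ {\bf asks for} $c$ if
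\[
e\text{ lacks }c,\qquad\Pr[v\text{ is thin in }e]\ge1-5\alpha,\qquad\Pr[c\text{ is rare for }e]\ge0.9 .
\]
In a given scheme, $e$ and $f$ are {\em close} if $v$ is thin in both and their windows share at least $(1-\rho)w$ vertices. We say that $e$ {\em dominates} $f$ if
\[
\Pr[e\text{ yields to }f\text{ at }v]<\alpha\qquad\text{and}\qquad\Pr[e\text{ and }f\text{ are close}]<1/2 .
\]
Define a digraph $D_v$ on the colors that are asked for at $v$. It has the arc $c\to c'$ if some edge asking for $c$ dominates every edge asking for $c'$.

{\em The digraph $D_v$ has no cycle of length at most $g$.} Such a cycle would give asking edges $e_1,\dots,e_n$, $n\le g$, each dominating the next one cyclically. With probability at least $1-6g\alpha=3/4$, the vertex $v$ is thin in all of them and none yields to the next. In such a scheme let $u_0$ be the $\prec$-last of the first vertices of their windows, and let $T_i=\{u\in W(e_i,v):u\succeq u_0\}$. Then $T_i$ consists of all $u\in e_i$ of the type of $v$ with $u_0\preceq u\prec v$, and so $|T_{i+1}\setminus T_i|\le\delta w$. One of these sets has $w$ elements, and going around the cycle we see that every $T_i$ contains all but $g\delta w$ of them. Thus any two of the edges are close with probability at least $3/4$, a contradiction.

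\step{The coloring rules.}
Coloring a vertex will {\em hurt} some colors. For each $j\ge1$, the {\em $j$-rank} of a color $c$ at $v$ is the largest $a$ such that $a=0$, or at least $x_j/(2r^2)$ earlier $G_j$-neighbors of $v$ hurt $c$ while it had $j$-rank at least $a-1$ there. Let $Q_{j,a}(v)$ be the set of colors of $j$-rank at least $a$ at $v$.

\begin{itemize}
\item[] {\bf Rule 1.} If $v$ has seed $i\ne0$ and some edge $f$ with $v\in F(f)$ lacks $i$, then $v$ gets color $i$. No color is hurt.
\item[] {\bf Rule 2.} Otherwise, if $D_v$ is nonempty, $v$ gets a color $i$ of $D_v$, and the in-neighbors of $i$ are hurt. We choose $i$ so that at most a $2\nu^2/g$ fraction of each $Q_{j,a}(v)$ with $a\le\log q$ is hurt.
\item[] {\bf Rule 3.} Otherwise $v$ gets any color. No color is hurt.
\end{itemize}
The choice in Rule 2 exists. There are at most $\nu^2$ sets $Q_{j,a}(v)$ in question. Spread weight $1$ evenly on each nonempty one, and apply Observation \ref{girth} to $D_v$.

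For fixed $j$ let $n_a=\max_v|Q_{j,a}(v)|$. Counting hurt colors on the earlier neighbors of a vertex gives, for $a\le\log q$,
\[
n_{a+1}\cdot\frac{x_j}{2r^2}\le O(\nu^{r+1}S_j)\cdot\frac{2\nu^2}g\,n_a .
\]
So $n_{a+1}\le n_a/2$ if $C_1$ is large, and all ranks are at most $\log q$. Now let $S_j/2<|e|\le S_j$. For given $c$ and $a$, fewer than $x_j$ vertices of $e$ hurt $c$ at $j$-rank exactly $a$. Otherwise one of them would have $x_j/(2r^2)$ earlier $G_j$-neighbors among the others, and the rank there would be larger. Consequently
\begin{equation}\label{hurt}
\text{at most $\nu x_j\le|e|/20$ vertices of $e$ hurt any given color.}
\end{equation}

\step{Counting the vertices of a deficient edge.}
Suppose that $|e|>t$ and that $e$ ends up with fewer than $t$ vertices of color $c$. Then it lacks $c$ at all of its vertices. We first set aside four kinds of vertices $v\in e$.
\begin{itemize}
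\item The vertices of $F(e)$. Those with seed $c$ get color $c$ by Rule 1, so $|F(e)|\le3qt$.
\item The vertices of $I(e)$ with nonzero seed. There are at most $|e|/2+t$ of them.
\item The vertices with $\Pr[v\text{ is thin in }e]+\varphi(e,v)<1-\alpha$. By Lemma \ref{scheme} there are at most $(\delta S+1)/\alpha\le t$.
\item The vertices for which, with probability at least $0.05$, $v$ is thin in $e$ but $c$ is not rare for $e$. A vertex lies in at most $w$ windows of $e$, so in each scheme this event occurs at no more than $t/\rho$ vertices. Hence there are at most $20t/\rho$ vertices of this kind.
\end{itemize}
At every remaining vertex $v$ the edge $e$ asks for $c$, so Rule 3 is not used. Let $i$ be the color of $v$. One of three cases occurs.

\step{Case 1. The vertex $v$ hurts $c$.}

\step{Case 2. Some edge $f_v\ni v$ lacks $i$, and $e$ yields to it with probability at least $\alpha$.}

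\step{Case 3. Some edge asks for $i$ and is close to $e$ with probability at least $1/2$.}

\medskip
Under Rule 2 this is the definition of $D_v$. Under Rule 1 the seed is nonzero, so $\varphi(e,v)<\alpha$, and $v$ is thin in $e$ with probability at least $1-2\alpha$. It is flat in the edge $f$ of Rule 1 with probability at least $4\alpha$. So we are in Case 2.

Case 1 occurs at most $|e|/20$ times by \eqref{hurt}.

Let $Y_i$ be the set of vertices of color $i$ in Case 2, and complete their edges $f_v$ to a star. In a given scheme, let $e$ yield to $f_v$ at $x$ vertices $v\in Y_i$. Each $f_v$ contains fewer than $t$ earlier vertices of $Y_i$. So if $x\ge2h^2t$, at least half of the $h$-subsets of these $x$ vertices are yielding staircases, and there are at least $t^h$ of them. By Lemma \ref{scheme} this has probability at most $\delta K^h$. Therefore
\[
\alpha|Y_i|\le\Ex x\le2h^2t+\delta K^hS\le3h^2t ,
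\]
and Case 2 occurs at most $3h^2qt/\alpha$ times.

In Case 3, with probability at least $0.4$, the vertex $v$ is thin in $e$ and at most $2\rho w$ earlier vertices in $W(e,v)$ have the color of $v$. We count the vertices with this property in one scheme. Cut the vertices of $e$ of each type into $\prec$-consecutive blocks of size $w$, with one shorter block at the end. At most $2|e|/w$ blocks contain a thin vertex. Suppose that a block has $n\ge r$ vertices of one color with the property. One of them has at least $n/(2r^2)$ earlier $G_0$-neighbors among the others, and by (b) these lie in its window. So $n\le4r^2\rho w$. Thus at most $8r^2\rho q|e|=|e|/50$ vertices have the property, and Case 3 occurs at most $|e|/20$ times.

Adding up, $|e|\le0.6|e|+O(qt/\alpha)$. Hence $|e|=O(q\nu^{r+4}t)$.
\end{proof}

\subsection{Coloring all edges}

We now let the large edges reserve $t$ vertices of each color, in such a way that every edge keeps many vertices uncolored.

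\begin{Theorem}\label{robust}
If $m_2(H)\le m$, $q\ge2$ and $t\ge t_0(m,q)$, then $m_{q,t}(H)\le Cq(\log q)^{r+4}\,t$.
\end{Theorem}

\begin{proof}
Let $L=\lceil C_2(\log q)^{r+4}\rceil$ with a large constant $C_2=C_2(m)$, and let $s=Lqt$. Let $t_j=B^jt$, with $B$ from Theorem \ref{two}, and let $n$ be minimal with $t_n\ge s$. Put $S=B^{\lceil\log q\rceil}t_n$. Repeated use of Theorem \ref{two} partitions $V$ into $q$ classes such that every edge of size at least $S$ has at least $t_n$ vertices in each.

In each class we form a chain $T_n\supseteq\dots\supseteq T_0$, starting with the whole class. We choose $T_{j-1}$ by Theorem \ref{two}, so that an edge with at least $t_j$ vertices in $T_j$ has at least $t_{j-1}$ vertices both in $T_{j-1}$ and in $T_j\setminus T_{j-1}$. The set $T_0$ of the $i$-th class gets color $i$. This serves all edges of size at least $S$.

Suppose that an edge has $x\ge2Bt$ vertices in a class. Take the largest $j\le n$ with $t_j\le x/2$. The edge has either $x/2$ vertices of the class outside $T_j$, or $t_{j-1}$ vertices in $T_j\setminus T_{j-1}$. In both cases at least $\min(x,s)/(2B^2)$ of its vertices in the class are uncolored. Summing over the classes, every edge of size at least $s$ has at least $(L-2B)qt/(2B^2)$ uncolored vertices.

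Apply Theorem \ref{bounded} to the traces of the edges of size less than $S$ on the uncolored vertices, with $K=S/t$. Since $\log(qK)=O(\log q+\log L)$, it serves all the remaining edges of size at least $s$ if $C_2$ is large.
\end{proof}

\begin{Theorem}\label{main}
For every $m$ and $\eps>0$ there is a $C(m,\eps)$ such that $m_2(H)\le m$ implies $m_k(H)\le C(m,\eps)k^{1+\eps}$ for all $k$.
\end{Theorem}

\begin{proof}
Fix $q$ so large that the number $L$ in the last proof is at most $q^\eps$. Apply Theorem \ref{robust}, then apply it inside every color class, and so on, for $j=\lceil\log_qk\rceil$ rounds. Every edge of size at least $t_0(Lq)^j$ gets all of the $q^j\ge k$ colors, and $t_0(Lq)^j\le t_0(qk)^{1+\eps}$. Surplus colors can be merged.
\end{proof}

\section{Discussion}

Theorem \ref{main} determines the exponent of $k$, but the linear bound asked for in \cite{survey} remains open.

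\begin{problem}
Is $m_k=O(k)$ for every hereditary family with $m_2<\infty$?
\end{problem}

The logarithmic factors in Theorem \ref{robust} come only from the ranks in the proof of Theorem \ref{bounded}, which we used to handle the long cycles of $D_v$. A positive answer to Problem 1 would remove them.

\begin{problem}
Is $m_{q,t}\le C(m_2)\,qt$ whenever $t$ is large in terms of $q$ and $m_2$?
\end{problem}

Because of the limit in Lemma \ref{scheme}, we have no explicit bound on $t_0(m,q)$, and hence none on the $o(1)$ term. If $t_0$ is polynomial in $q$, then $O(\log\log k)$ rounds suffice in the last proof, and $m_k\le k\exp(O((\log\log k)^2))$ follows. The dependence of our constants on $m$ is not explicit either, so the following question of \cite{survey} is answered here only for fixed $m_2$.

\begin{problem}
Is $m_k$ bounded by a polynomial in both $k$ and $m_2$?
\end{problem}

\end{document}
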